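# Generating diffusions with fractional Brownian motion: feedback, all Hurst parameters, and quenched limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer and Li proved that slow–fast systems driven by fractional Brownian motion with $H>1/3$ converge to diffusions, and left open the case where the slow variable feeds back into the fast one. We settle this case for elliptic fast diffusions on compact manifolds. The theorem holds for every $H\in(0,1)$ and for almost every fixed fractional path. For $H>1/2$ we also identify the fluctuations around the averaged equation in the presence of feedback. Finally, we prove averaging, with the optimal exponent, for every deterministic driver of Hölder regularity above $1/2$.

## 1. Introduction

Let $\mathcal Y$ be a compact connected Riemannian manifold without boundary. Let $B$ be an $m$-dimensional fractional Brownian motion (fBm) with $E(B^k_t-B^k_s)^2=|t-s|^{2H}$, and let $W$ be an independent Brownian motion. The fast variable $Y^\varepsilon\in\mathcal Y$ solves
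$$dY^\varepsilon=\varepsilon^{-1}V_0(X^\varepsilon,Y^\varepsilon)\,dt+\varepsilon^{-1/2}\sum_{j=1}^qV_j(X^\varepsilon,Y^\varepsilon)\circ dW^j.\tag{1}$$
The slow variable $X^\varepsilon\in\mathbb R^d$ solves one of
$$dX^\varepsilon=F_0(X^\varepsilon,Y^\varepsilon)\,dt+\varepsilon^{1/2-H}\sum_{k=1}^mF_k(X^\varepsilon,Y^\varepsilon)\,dB^k,\tag{2}$$
$$dX^\varepsilon=F_0(X^\varepsilon,Y^\varepsilon)\,dt+\sum_{k=1}^mF_k(X^\varepsilon,Y^\varepsilon)\,dB^k.\tag{3}$$
The initial point $(x_0,y_0)$ and the horizon $T$ are fixed. *Feedback* means that the $V_j$ depend on $x$.

**Standing assumption.** The $F_k$ and the vector fields $V_j$ are smooth in $(x,y)$ and bounded with all derivatives. The operator $\mathcal L=V_0+\frac12\sum_{j\ge1}V_j^2$, which acts in $y$, is elliptic uniformly in $(x,y)$.

Let $P_t=e^{t\mathcal L}$ be the semigroup with $x$ frozen, and $\mu_x$ its invariant probability measure. Put
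$$\Pi f(x)=\bar f(x)=\int f(x,y)\,\mu_x(dy),\qquad S_t=P_t-\Pi .$$

### 1.1 Previous results

* Bourguin, Gailus and Spiliopoulos [BGS] used Poisson equations to obtain rates and fluctuations for $H>1/2$, with small fractional noise and no feedback.
* Hairer and Li [HL20] proved averaging for (1), (3), with feedback and $H>1/2$. Their convergence is in probability jointly in $(B,W)$. They ask whether averaging holds for any given Hölder path in place of $B$.
* Hairer and Li [HL22] proved a diffusion limit for (2), jointly in both noises, for $H>1/3$ and without feedback. They write: "At the moment, we are unfortunately unable to cover the case when $X$ feeds back into the dynamics of $Y$."
* Li, Piernot, Sobczak and Ying [LPSY] identified the fluctuations of (3), of order $\varepsilon^{H-1/2}$, again jointly in both noises and without feedback.
* Yang and Xu [YX] treat fluctuations with feedback when the fractional noise is multiplied by $\sqrt\varepsilon$, or when its coefficient does not depend on $y$. The rough averaging theorems of [PIX, LLPX] also require that coefficient to be independent of $y$.

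### 1.2 New results

For $k\geq1$ define
$$G_k=\frac12\int_0^\infty\tau^{2H}\mathcal L^2P_\tau F_k\,d\tau .$$
In terms of fractional powers, $G_k=\frac12\Gamma(2H+1)(-\mathcal L)^{1-2H}(F_k-\bar F_k)$. Set
$$a=\sum_{k=1}^m\Pi(F_k\otimes G_k+G_k\otimes F_k),\qquad b=\sum_{k=1}^m\Pi\big((F_k\cdot\nabla_x)G_k\big),\qquad \mathcal A=\tfrac12a:\nabla^2+b\cdot\nabla .\tag{4}$$
Section 2.1 shows that $a$ and $b$ are smooth and bounded with all derivatives, that $a\ge0$, and that $\sigma=a^{1/2}$ is Lipschitz.

Equation (2) is interpreted through a rough path lift $\mathbf B$ of $B$, as explained in Section 2.2. Put
$$c=\tfrac12-H\quad\text{if }H<\tfrac12,\qquad c=\tfrac12(1-H)\quad\text{if }H\ge\tfrac12 .$$
For $H\ge1/2$, the *admissible lift* is the Young or Stratonovich lift. For $H<1/2$, an admissible lift is any weakly geometric, locally $\alpha$-Hölder lift with $\max(0,H-c/8)<\alpha<H$. This includes the canonical lift when $H>1/4$ [CQ] or $m=1$. Admissible lifts exist for every $H$ and $m$ [LV].

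Below, $W'$ denotes a standard Brownian motion in $\mathbb R^d$.

**Theorem A (diffusion limit with feedback).** *Let $H\in(0,1)$. If $H\ge1/2$, assume $\bar F_k=0$ for $k\ge1$. For almost every path $B$ and every admissible lift of it, the solution $X^\varepsilon$ of (1), (2) converges in law in $C([0,T];\mathbb R^d)$, with respect to $W$ alone, to the solution of*
$$dX=(\bar F_0+b)(X)\,dt+\sigma(X)\,dW',\qquad X_0=x_0.\tag{5}$$
*In particular, the limit depends neither on the path nor on its lift.*

For (3), let $\Psi_t$ be the flow of the Young equation
$$d\bar X=\bar F_0(\bar X)\,dt+\sum_{k=1}^m\bar F_k(\bar X)\,dB^k,$$
and put $\bar X_t=\Psi_t(x_0)$ and $J_t=D\Psi_t(x_0)$.

**Theorem B (fluctuations with feedback).** *Let $H>1/2$ and let $X^\varepsilon$ solve (1), (3). For almost every path $B$, the process $\Xi^\varepsilon=\varepsilon^{1/2-H}(X^\varepsilon-\bar X)$ converges in law in $C([0,T];\mathbb R^d)$, with respect to $W$ alone, to*
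$$\Xi_t=J_t\int_0^tJ_s^{-1}\sigma(\bar X_s)\,dW'_s .$$

**Theorem C (averaging for every path).** *Let $B$ be any deterministic $\beta$-Hölder path, $\beta\in(1/2,1)$, and let $X^\varepsilon$ solve (1), (3). For every $p\in[2,\infty)$ there is $C$ such that, for small $\varepsilon$,*
$$\Big\|\sup_{t\le T}|X^\varepsilon_t-\bar X_t|\Big\|_{p}\le C\varepsilon^{\beta-1/2}.$$
*If $a(x_0)\neq0$ for some $H$, no larger exponent is valid for all $\beta$-Hölder paths.*

**Theorem D (Hölder topologies).** *If the lift is $\alpha$-Hölder for every $\alpha<H$, as the canonical lifts are, then Theorems A and B hold in $C^\gamma$ for every $\gamma<\min(H,1/2)$.*

For a measurable choice of lift, integrating over $B$ gives the corresponding limit theorems jointly in both noises.

Without feedback, (4) is the formula of [HL22]. With feedback, the derivative in $b$ also acts on the fractional power of $\mathcal L$. For example, take $d=m=1$, $\mathcal Y=\mathbb R/2\pi\mathbb Z$, $\mathcal L=\ell(x)\partial_y^2$ and $F_1=\cos y$. Then
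$$\mathcal A\psi=\tfrac14\Gamma(2H+1)\,(\ell^{1-2H}\psi')'.$$
So for $H\ne1/2$ feedback creates a drift, although neither $F_1$ nor $\mu_x$ depends on $x$.

Our geometric setting is that of the feedback theorem in [HL20]. Without feedback, [HL22, LPSY] allow more general fast Markov processes. We do not address convergence of flows.

### 1.3 Method

We start from the idea of [BGS]: remove the fast oscillations by a Poisson equation, and exploit the independence of the two noises. Here we freeze $B$ and put the noise itself on the right side of the Poisson equation. Formally, in fast time and with driver $w$,
$$(\partial_r+\mathcal L)\chi=-\sum_k(F_k-\bar F_k)\cdot\nabla\psi\;\dot w^k_r .$$
The solution depends on the future of $B$. This is harmless, because all our martingales are martingales in $W$.

Time-dependent correctors are familiar in parabolic homogenization (see [KPP]). We also use perturbed test functions [PSV, EK] and the Doss–Sussmann flow transformation, in its rough form from [CDFO].

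## 2. Preliminaries

Outside Section 4, $B$ is fixed, and $E$ and $\|\cdot\|_p$ refer to $W$. Repeated indices $k,l$ are summed from $0$ to $m$, and $D_k=F_k\cdot\nabla_x$.

For a function of $(x,y)$, the notation $f=O(h)$ means that $f$ **and each of its derivatives** in $(x,y)$ are bounded by a constant times $h$. The constant may depend on the order of the derivative, but not on $\varepsilon$ or on time parameters. The $F_k$ may depend on $\varepsilon$, provided $F_k=O(1)$.

### 2.1 The frozen semigroup

**Lemma 1.** *There is $\lambda>0$ such that $f=O(1)$ implies $\Pi f=O(1)$ and $\partial_t^jS_tf=O(e^{-\lambda t})$ for each $j\geq0$.*

*Proof.* For some $\lambda>0$ and all $r$, uniformly in $x$,
$$\|S_tg\|_{C^r(\mathcal Y)}\le C_re^{-2\lambda t}\|g\|_{C^r(\mathcal Y)}.$$
For $t\le1$ this follows by differentiating the frozen SDE in its initial point. For $t\ge1$ it follows from Doeblin's condition and the parabolic estimate $\|P_1g\|_{C^r}\le C_r\|g\|_\infty$. Both hold uniformly by ellipticity and compactness.

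For a multi-index $i$, the function $u^i_t=\partial_x^iP_tf$ satisfies
$$\partial_tu^i=\mathcal Lu^i+\sum_{0<j\le i}\binom ij(\partial_x^j\mathcal L)u^{i-j}.$$
The operators $\partial_x^j\mathcal L$ differentiate only in $y$ and have no zeroth-order term. Since $\nabla_yP_t=\nabla_yS_t$, Duhamel's formula and induction on $|i|$ give
$$\|\nabla_yu^i_t\|_{C^r(\mathcal Y)}\le C_{i,r}(1+t)^{|i|}e^{-2\lambda t}\quad\text{for all }r.$$
Hence $\mathcal LP_tf=O(e^{-\lambda t})$. Now use $S_tf=-\int_t^\infty\mathcal LP_sf\,ds$, together with $\Pi f=f-S_0f$ and $\partial_t^jS_tf=S_t\mathcal L^jf$. ∎

Thus $G_k,a,b=O(1)$ and $\Pi G_k=0$.

To see that $a\geq0$, fix $x,v\in\mathbb R^d$ and put $R(\tau)=\sum_{k\ge1}\Pi\big((v\cdot F_k)\,S_\tau(v\cdot F_k)\big)(x)$. This is an exponentially decaying stationary covariance function. Integration by parts gives
$$v^\top a(x)v=\int_0^\infty\tau^{2H}R''(\tau)\,d\tau=\begin{cases}2H(1-2H)\int_0^\infty\tau^{2H-2}(R(0)-R(\tau))\,d\tau,&H<\frac12,\\ R(0),&H=\frac12,\\ 2H(2H-1)\int_0^\infty\tau^{2H-2}R(\tau)\,d\tau,&H>\frac12.\end{cases}$$
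Each expression is positive if $R(0)>0$ and zero otherwise. In the last case, write $\tau^{2H-2}$ as a positive mixture of decaying exponentials and use Bochner's theorem.

In particular, for every $H$, $a(x)=0$ exactly when all $F_k(x,\cdot)$, $k\ge1$, are constant. The square root $\sigma$ is Lipschitz by [SV, Theorem 5.2.3].

### 2.2 Rough drivers

A *driver* $\mathbf w$ is a weakly geometric $\alpha$-Hölder rough path, for some $\alpha\in(0,1)$, with homogeneous norm $\|\mathbf w\|_\alpha$. Its first two levels are written $w^k_{s,t}$ and $\mathbf w^{kl}_{s,t}=\iint_{s<r<u<t}dw^k_r\,dw^l_u$. For $\alpha>1/2$ the second level is a Young integral. Convergence of drivers means uniform convergence with bounded norms.

We use three standard facts [FV, Chapters 8–11].

* **(R1)** Every driver is a limit of lifts of Lipschitz paths with norms at most $C\|\mathbf w\|_\alpha$.
* **(R2)** For vector fields that are $O(1)$, the flow $\Phi_t$ consists of diffeomorphisms, with $\Phi_t^{\pm1}-\mathrm{id}=O(1)$ and $\Phi_t-\Phi_s=O(|t-s|^\alpha)$. These bounds are uniform for bounded times and bounded $\|\mathbf w\|_\alpha$. When drivers converge, $\Phi^{\pm1}$ and their spatial derivatives converge uniformly.
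* **(R3)** Adjoining a component $\theta t$ is a continuous operation. On intervals of length at most one, the resulting driver has norm at most $C(|\theta|+\|\mathbf w\|_\alpha)$.

Consider (1) together with
$$dX=F_k(X,Y)\,d\mathbf Z^k,\tag{6}$$
where $\mathbf Z$ is a deterministic driver in $\mathbb R^{1+m}$. Embed $\mathcal Y$ in a Euclidean space and extend the coefficients so that they remain $O(1)$. Let $\Phi_t(x,y)$ be the flow of $dx=F_k(x,y)\,d\mathbf Z^k$, $dy=0$. Regard $V_j$ as a vector field in $(x,y)$, and put $\widetilde V_j=(D\Phi_t)^{-1}V_j\circ\Phi_t$. We define $(X_t,Y_t)=\Phi_t(\zeta_t)$, where
$$d\zeta=\varepsilon^{-1}\Big(\widetilde V_0+\tfrac12\sum_{j\ge1}D\widetilde V_j\,\widetilde V_j\Big)(t,\zeta)\,dt+\varepsilon^{-1/2}\sum_{j\ge1}\widetilde V_j(t,\zeta)\,dW^j.\tag{7}$$

For Lipschitz drivers this is the classical solution, by Itô's formula. By (R2) and stability of Itô equations, convergence of drivers implies convergence of solutions in $L^p$, uniformly in time and in the initial point. So $(X,Y)$ is the limit of the classical solutions, and it is a time-inhomogeneous Markov process.

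For the canonical lift of fBm this is the interpretation by smooth approximation used in [HL22]. For $\alpha>1/2$ it is the usual Young–Itô solution. Indeed, the approximating fast paths converge in probability in $C^\gamma$ for all $\gamma<1/2$, so the Young equation passes to the limit.

We shall integrate only smooth kernels against drivers. For Lipschitz $w$, integration by parts gives $\int_s^tg\,dw=g(t)w_{s,t}-\int_s^tg'(r)w_{s,r}\,dr$ and
$$\begin{aligned}\iint_{s<r<u<t}g(r,u)\,dw^k_rdw^l_u={}&g(s,t)\mathbf w^{kl}_{s,t}+\int_s^t\partial_1g(r,t)\mathbf w^{kl}_{r,t}\,dr-\int_s^t\partial_2g(s,u)\mathbf w^{kl}_{s,u}\,du\\&-\iint_{s<r<u<t}\partial_1\partial_2g(r,u)\,\mathbf w^{kl}_{r,u}\,dr\,du.\end{aligned}\tag{8}$$
For general drivers we take these formulas as definitions, and we integrate over rectangles by iteration. Additivity in the domain follows from (R1).

Suppose the driver has norm at most $\rho$ on unit intervals, and the kernel and its time derivatives are $O(h)$. Then a single integral over a unit interval is $O(h\rho)$, and a double integral over a unit triangle or square is $O(h\rho^2)$.

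### 2.3 One unit of fast time

**Lemma 2.** *Consider (1), (6) with $\varepsilon=1$ and a driver $\mathbf w$ on $[0,1]$ with $\|\mathbf w\|_\alpha\le\rho\le1$. Let $Qf(x,y)=E_{x,y}f(X_1,Y_1)$. For $f=O(1)$,*
$$Qf=P_1f+Q^1f+Q^2f+O(\rho^3),$$
*where*
$$Q^1f=\int_0^1P_rD_kP_{1-r}f\,dw^k_r=O(\rho),$$
$$Q^2f=\iint_{0<r<u<1}P_rD_kP_{u-r}D_lP_{1-u}f\,dw^k_rdw^l_u=O(\rho^2).$$
*Moreover, $\|\sup_{t\le1}|X_t-x|\|_p\le C_p\rho$. One may add a fixed linear function of $x$ to $f$. Ellipticity is not needed.*

*Proof.* Let $\mathbf v$ be the dilation of $\mathbf w$ by $1/\rho$. By (R1), it suffices to treat Lipschitz $v$, with constants that depend on $v$ only through a bound on $\|\mathbf v\|_\alpha$.

Drive the system by $\mathbf v$ and replace $F_k$ by $zF_k$, where $|z|\le1$. The original system is $z=\rho$. Regard $z$ as an extra constant coordinate, and cut off the factor $z$ smoothly outside $[-1,1]$.

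By (R2), $\Phi_t-\mathrm{id}$ and the coefficients of (7) are $O(1)$ as functions of $(z,x,y)$. The standard moment bounds for derivatives of Itô flows therefore apply. They show that all derivatives of positive order of $(X,Y)$ in $(z,x,y)$ are bounded in $L^p(\Omega;C[0,1])$.

Since $X\equiv x$ when $z=0$, the displacement bound follows. Also, if $Q^z_t$ denotes the transition operator over $[0,t]$, all derivatives of positive order of $Q_1^zf(x,y)$ in $(z,x,y)$ are bounded. These bounds involve only derivatives of $f$ of positive order. Hence the second-order Taylor expansion at $z=0$ has remainder $O(|z|^3)$.

To identify the coefficients, apply Itô's formula to $P_{t-u}f(X_u,Y_u)$:
$$Q^z_tf=P_tf+z\int_0^tQ^z_uD_lP_{t-u}f\,dv^l_u.$$
Iterating this identity gives the coefficients of $z$ and $z^2$. At $z=\rho$ these terms are $Q^1f$ and $Q^2f$. ∎

## 3. The corrector

Let $(X,Y)$ solve (1), (6), where $\mathbf Z$ may depend on $\varepsilon$. Put
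$$\mathbf w_{r,u}=\mathbf Z_{\varepsilon r,\varepsilon u},\qquad N=\lceil T/\varepsilon\rceil,\qquad(x_n,y_n)=(X_{\varepsilon n},Y_{\varepsilon n}).$$
Assume that $\|\mathbf w\|_\alpha\le\rho\le1$ on every subinterval of $[0,N]$ of length at most one. Let $Q_n,Q_n^1,Q_n^2$ be the operators of Lemma 2 for the interval $[n,n+1]$. Thus $Q_n$ is the transition operator of the chain $(x_n,y_n)$.

Let $\Psi_t$ be the flow of the averaged equation $dx=\bar F_k(x)\,d\mathbf Z^k$. A *test family* is a family of functions of $x$ of the form
$$\varphi_t=\varphi_0\circ\Psi_t^{-1},\qquad 0\le t\le\varepsilon N,$$
such that $\varphi_t=O(1)$. In this section we also allow $\varphi_t$ to be a fixed linear function plus $O(1)$. Write $\psi_n=\varphi_{\varepsilon n}$.

For a function $\psi$ of $x$, define
$$K_{kl}(\tau)\psi=\Pi D_kS_\tau D_l\psi,\qquad A_n\psi=\iint_{n<r<n+1,\ r<u<N}K_{kl}(u-r)\psi\;dw^k_rdw^l_u .$$
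Summing over unit intervals and using Lemma 1, we get $A_n\psi=O(\rho^2)$ whenever $\nabla\psi=O(1)$.

**Proposition 3.** *For every test family there are deterministic functions $f_n(x,y)=\psi_n(x)+O(\rho)$ such that*
$$Q_nf_{n+1}-f_n=A_n\psi_{n+1}+O(\rho^3),\qquad0\le n<N.$$

*Proof.* Write $\psi=\psi_{n+1}$. Lemma 2, applied with $V_j=0$ and with $\bar F_k$ in place of $F_k$, gives
$$\psi_n=\psi+\bar Q_n^1\psi+\bar Q_n^2\psi+O(\rho^3),$$
where
$$\bar Q^1_n\psi=w^l_{n,n+1}\Pi D_l\psi,\qquad\bar Q_n^2\psi=\mathbf w^{kl}_{n,n+1}\Pi D_k\Pi D_l\psi .$$

Define the first corrector by
$$\chi_n\psi=\int_n^NS_{u-n}D_l\psi\;dw^l_u .$$
It is $O(\rho)$ by Lemma 1, and $\Pi\chi_n=0$. Since $P_t\psi=\psi$, it solves the Poisson equation
$$\chi_n\psi-P_1\chi_{n+1}\psi=\int_n^{n+1}S_{u-n}D_l\psi\,dw_u^l=Q_n^1\psi-\bar Q_n^1\psi .\tag{9}$$

Up to errors $O(\rho^3)$, we have
$$Q_n(\psi+\chi_{n+1}\psi)=\psi+Q_n^1\psi+Q_n^2\psi+P_1\chi_{n+1}\psi+Q_n^1\chi_{n+1}\psi,$$
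$$\psi_n+\chi_n\psi_n=\psi+\bar Q_n^1\psi+\bar Q_n^2\psi+\chi_n\psi+\chi_n\bar Q^1_n\psi .$$
By (9), the difference of the left sides is $e_n+O(\rho^3)$, where
$$e_n=(Q_n^2-\bar Q_n^2)\psi+Q_n^1\chi_{n+1}\psi-\chi_n\bar Q_n^1\psi=O(\rho^2).$$

Apply $\Pi$, using $\Pi P_t=\Pi$ and $P_sS_t=S_{s+t}$. The first term gives the integral of $K_{kl}(u-r)\psi$ over $n<r<u<n+1$. The second gives its integral over $n<r<n+1<u<N$. The third vanishes. Therefore $\Pi e_n=A_n\psi_{n+1}$.

Define the second corrector by $g_n=\sum_{j=n}^{N-1}S_{j-n}e_j$, which is $O(\rho^2)$ by Lemma 1. Then
$$Q_ng_{n+1}-g_n=P_1g_{n+1}-g_n+O(\rho^3)=\Pi e_n-e_n+O(\rho^3).$$
The functions $f_n=\psi_n+\chi_n\psi_n+g_n$ have the required properties. ∎

Put $I_t=\varphi_t(X_t)$, and introduce the martingale
$$M_n=\sum_{j<n}\big[f_{j+1}(x_{j+1},y_{j+1})-Q_jf_{j+1}(x_j,y_j)\big].$$
Proposition 3 gives
$$\Big|I_{\varepsilon n}-I_0-M_n-\sum_{j<n}A_j\psi_{j+1}(x_j)\Big|\le C(\rho+n\rho^3),\tag{10}$$
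and the same estimate holds between any two grid times.

**Lemma 4.** *Let $p\ge2$, $0\le s<t\le\varepsilon N$ and $h=(t-s)/\varepsilon$. If $h\le1$, then*
$$\varphi_t-\varphi_s=O(\rho h^\alpha),\qquad\Big\|\sup_{s\le r\le t}\big(|X_r-X_s|+|I_r-I_s|\big)\Big\|_p\le C\rho h^\alpha.\tag{11}$$
*Moreover $\|M_{n+1}-M_n\|_p\le C\rho$. If $h\ge1$, then*
$$\Big\|\sup_{s\le r\le t}|I_r-I_s|\Big\|_p\le C(\rho h^{1/2}+\rho^2h).\tag{12}$$

*Proof.* If $h\le1$, rescale $[s,t]$ to $[0,1]$. The driver then has norm at most $\rho h^\alpha$, and the fast vector fields are $hV_0$ and $\sqrt h\,V_j$. Lemma 2, applied to this system and to the averaged flow, gives (11).

By Proposition 3, $M_{n+1}-M_n$ differs from $I_{\varepsilon(n+1)}-I_{\varepsilon n}$ by at most $C\rho$. This gives the bound on martingale increments.

For (12), use (10) between grid times. The Burkholder and Minkowski inequalities bound the martingale part by $C\rho h^{1/2}$. The other terms contribute at most $C(\rho+\rho^2h)$. By (11), the largest oscillation of $I$ within one of the at most $h+2$ grid intervals has $L^p$ norm at most $C\rho h^{1/p}\le C\rho h^{1/2}$. ∎

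**Proof of the estimate in Theorem C.** Take $Z=(t,B)$, $\alpha=\beta$ and $\rho=C\varepsilon^\beta$. By (R2), each coordinate of $\Psi_t^{-1}$ is a test family. So (12) gives
$$\Big\|\sup_{t\le T}|\Psi_t^{-1}(X_t^\varepsilon)-x_0|\Big\|_p\le C(\varepsilon^{\beta-1/2}+\varepsilon^{2\beta-1})\le C\varepsilon^{\beta-1/2}.$$
The maps $\Psi_t$ are uniformly Lipschitz, and the estimate follows. ∎

## 4. A pathwise property of fractional Brownian motion

This is the only place where the law of $B$ is used. Let $\alpha$ be the exponent of the admissible lift. For $H\ge1/2$, choose any $\alpha\in(H-c/8,H)$. Set
$$\kappa=H-\alpha,\qquad\nu=c/4-2\kappa>0.$$
Note that $c<1/2$, $c\le1-H$ and $\kappa<1/16$.

**Lemma 5.** *There is a set of paths $B$ of full measure with the following property. For every admissible lift and every $T$, there is $C$ such that*
$$\Big|\int_s^t\mathbf B^{kl}_{r,r+\delta}\,dr-\tfrac12\mathbf 1_{k=l}\,\delta^{2H}(t-s)\Big|\le C\,\delta^{2\alpha+c}(t-s)^{1-c}\tag{13}$$
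*for all $0\le s\le t\le T$, $0<\delta\le T$ and $1\le k,l\le m$.*

*Proof.* If $t-s\le\delta$, use $|\mathbf B^{kl}_{r,r+\delta}|\le C\delta^{2\alpha}$. From now on assume $\delta\le t-s$.

The covariance $R_\delta(\tau)=E[B^1_{r,r+\delta}B^1_{r+\tau,r+\tau+\delta}]$ satisfies
$$|R_\delta(\tau)|\le C\delta^{2H}(1+|\tau|/\delta)^{2H-2}\le C\delta^{2H+c}|\tau|^{-c}.$$
In each of two cases we define a variable $\Theta(s,t,\delta)$ in the second Wiener chaos with
$$E\Theta^2\le C\delta^{4H+2c}(t-s)^{2-2c}.\tag{14}$$

*Case 1: $k=l$, or $H\ge1/2$.* Let $\Theta$ be the expression inside the absolute value in (13). We claim that
$$|\mathrm{Cov}(\mathbf B^{kl}_{r,r+\delta},\mathbf B^{kl}_{r',r'+\delta})|\le R_\delta(r-r')^2 .$$
For $k=l$, every geometric lift has $\mathbf B^{kk}=\frac12(B^k)^2$, so the covariance is $\frac12R_\delta^2$. For $k\ne l$ and $H=1/2$, Itô's isometry gives the same value.

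For $k\ne l$ and $H>1/2$, the covariance is the integral of
$$H^2(2H-1)^2|u-u'|^{2H-2}|v-v'|^{2H-2}$$
over a product of two triangles. Enlarging the triangles to squares gives the upper bound $R_\delta^2$. This proves the claim. Since $2c<1$, integration over $r,r'$ proves (14).

*Case 2: $k\ne l$ and $H<1/2$.* Put $\Theta=\int_s^tB^k_{s,r}B^l_{r,r+\delta}\,dr$, which does not involve the lift. By independence of the components,
$$E\Theta^2\le(t-s)^{2H+1}\int_{\mathbb R}|R_\delta|\le C\delta^{2H+1}(t-s)^{2H+1}.$$
This is (14), because $2c=1-2H$. For any lift, Chen's relation gives
$$\int_s^t\mathbf B^{kl}_{r,r+\delta}\,dr+\Theta=\int_t^{t+\delta}\mathbf B^{kl}_{s,r}\,dr-\int_s^{s+\delta}\mathbf B^{kl}_{s,r}\,dr .$$
The right side is bounded by $C\delta(t-s)^{2\alpha}\le C\delta^{2\alpha+c}(t-s)^{1-c}$, since $1-2\alpha\ge c$.

It remains to prove, in both cases, that almost surely $|\Theta|\le C\omega$, where $\omega=\delta^{2\alpha+c}(t-s)^{1-c}$. It suffices to do this for rational $\alpha<H$ and integer $T$. By (14) and Gaussian hypercontractivity,
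$$P(|\Theta|>\omega)\le C_p\delta^{2\kappa p}\quad\text{for every }p.$$

In the set of parameters $(s,t,\delta)$ with $2^{-j-1}T\le\delta\le2^{-j}T$, choose a $2^{-3j/\alpha}$-net with at most $C2^{9j/\alpha}$ points. For $p$ large, Borel–Cantelli gives $|\Theta|\le C\omega$ on all these nets, with a random constant $C$.

Almost surely $\Theta$ is $\alpha$-Hölder in $(s,t,\delta)$. Passing to a nearest net point therefore changes $\Theta$ by at most $C2^{-3j}\le C\delta^{2\alpha+1}\le C\omega$. It changes $\omega$ by a bounded factor. This proves the bound for all parameters. ∎

## 5. The approximate martingale problem

Fix a path and a lift as in Lemma 5. Take
$$\mathbf Z=(\theta t,\ \varepsilon^{1/2-H}\mathbf B),\qquad0\le\theta\le\varepsilon^{c-1/2}.\tag{15}$$
Both $\theta=1$ and $\theta=\varepsilon^{1/2-H}$ are allowed. By (R3), Section 3 applies for small $\varepsilon$, with $\rho=C\varepsilon^{1/2-\kappa}$. Let $(\mathcal F_t)$ be the filtration of $W$.

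**Proposition 6.** *For every test family $\varphi_t=O(1)$ there is a continuous $(\mathcal F_t)$-martingale $\widetilde M$ such that*
$$E\sup_{t\le T}\Big|\varphi_t(X_t)-\varphi_0(x_0)-\int_0^t\mathcal A\varphi_s(X_s)\,ds-\widetilde M_t\Big|\le C\varepsilon^\nu .$$

*Proof.* Let $L=\lceil\varepsilon^{-1/4}\rceil$.

*Step 1: one window.* We show that for $\psi=O(1)$ and integers $0\le i<j\le N$ with $j-i\le L$,
$$\sum_{n=i}^{j-1}A_n\psi=\varepsilon(j-i)\,\mathcal A\psi+O(L\varepsilon^{1+\nu}).\tag{16}$$

The left side is the integral of $K_{kl}(u-r)\psi$ over the triangle $i<r<u<j$ and the rectangle $i<r<j<u<N$. By exponential decay, the rectangle contributes $O(\rho^2)$.

On the triangle, apply (8). Chen's relation gives $|\mathbf w^{kl}_{r,u}|\le C\rho^2(1+u-r)^2$, so the first three terms of (8) are $O(\rho^2)$. Hence
$$\sum_{n=i}^{j-1}A_n\psi=\int_0^{j-i}K_{kl}''(h)\psi\,\Big(\int_i^{j-h}\mathbf w^{kl}_{r,r+h}\,dr\Big)dh+O(\rho^2).$$

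If $k=0$ or $l=0$, then
$$|\mathbf w^{kl}_{r,r+h}|\le C\varepsilon\theta\rho(1+h)^2\le C\varepsilon^{1+c-\kappa}(1+h)^2,$$
so these terms contribute $O(L\varepsilon^{1+\nu})$.

If $k,l\ge1$, the inner integral equals $\varepsilon^{-2H}\int_{\varepsilon i}^{\varepsilon(j-h)}\mathbf B^{kl}_{r,r+\varepsilon h}\,dr$. By (13), it differs from $\frac12\mathbf 1_{k=l}\,h^{2H}\varepsilon(j-i-h)$ by at most
$$Ch^{2\alpha+c}\varepsilon^{1-2\kappa}L^{1-c}\le Ch^{2\alpha+c}L\varepsilon^{1+\nu}.$$
In the main term, replacing $j-i-h$ by $j-i$ and extending the $h$-integral to infinity costs $O(\varepsilon)$, again by exponential decay. Finally,
$$\frac12\sum_{k=1}^m\int_0^\infty h^{2H}K_{kk}''(h)\psi\,dh=\sum_{k=1}^m\Pi D_k(G_k\cdot\nabla\psi)=\mathcal A\psi .$$
Since $\varepsilon+\rho^2\le CL\varepsilon^{1+\nu}$, this proves (16).

*Step 2: freezing.* Cut $[0,N]$ into windows whose left endpoints $i$ are multiples of $L$. If $[n,n+1]$ and $s/\varepsilon$ lie in the window starting at $i$, then (11) gives
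$$|A_n\psi_{n+1}(x_n)-A_n\psi_i(x_i)|\le C\rho^2(L\rho+|x_n-x_i|),$$
$$|\mathcal A\varphi_s(X_s)-\mathcal A\psi_i(x_i)|\le C(L\rho+|X_s-x_i|).$$
Both displacements have expectation at most $CL\rho$. Sum these errors, and apply (16) to each complete or incomplete window. We obtain
$$E\max_{n\le N}\Big|\sum_{j<n}A_j\psi_{j+1}(x_j)-\int_0^{\varepsilon n}\mathcal A\varphi_s(X_s)\,ds\Big|\le C(NL\rho^3+L\rho+\varepsilon^\nu)\le C\varepsilon^\nu,$$
because $1/4-3\kappa\ge\nu$. Together with (10), this proves the assertion at grid times, with the martingale $M_n$.

*Step 3: intermediate times.* Put $\widetilde M_t=E[M_N\mid\mathcal F_t]$. By Lemma 4 and Doob's inequality, the oscillations of $I$ and $\widetilde M$ on one grid interval have $L^4$ norm at most $C\rho$. Their maximum over all intervals therefore has expectation at most $CN^{1/4}\rho\le C\varepsilon^\nu$. The time integral varies by at most $C\varepsilon$ on each interval. ∎

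We use the following standard criterion.

**Lemma 7.** *Let $\mathcal G_t$ be the generator of an Itô equation on $\mathbb R^d$ whose coefficients are bounded, continuous, and uniformly Lipschitz in space. Let $U^\varepsilon$ be continuous adapted processes with $U_0^\varepsilon=u_0$. Suppose that for each $\varphi\in C_c^\infty$ there are continuous martingales $M^\varepsilon$ with*
$$E\sup_{t\le T}\Big|\varphi(U^\varepsilon_t)-\varphi(u_0)-\int_0^t\mathcal G_s\varphi(U_s^\varepsilon)\,ds-M^\varepsilon_t\Big|\to0.$$
*Then $U^\varepsilon$ converges in law in $C([0,T];\mathbb R^d)$ to the solution of that equation started at $u_0$.*

*Proof.* Stop all processes at $T$, and view them in the one-point compactification of $\mathbb R^d$. Each $\varphi(U^\varepsilon)$ is uniformly close in $L^1$ to a martingale plus the integral of a uniformly bounded process. The criteria [EK, Theorems 3.9.1 and 3.9.4] therefore give relative compactness in Skorokhod space along any sequence $\varepsilon\to0$.

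Every limit $U$ solves the martingale problem for $\mathcal G$, with test functions extended by zero at infinity. Take a cutoff $0\le\varphi_R\le1$ supported in the ball of radius $R$ about $u_0$, with $\varphi_R(u_0)=1$ and $|\mathcal G_t\varphi_R|\le C/R$. Then $1-\varphi_R(U_t)+Ct/R$ is a nonnegative submartingale with mean at most $2Ct/R$. By Doob's inequality, $U$ leaves the ball with probability at most $2CT/R$.

So $U$ stays in $\mathbb R^d$, where the martingale problem is well posed. The limit is continuous, and the convergence therefore holds in the uniform topology. ∎

## 6. Proofs of the limit theorems

### Proof of Theorem A

Use (15) with $\theta=1$. Let $\Psi^\varepsilon$ be the averaged flow, and let $\Psi^0$ be the flow of $\bar F_0$.

If $H\ge1/2$, the centering assumption gives $\Psi^\varepsilon=\Psi^0$. If $H<1/2$, the drivers converge to $(t,0)$. In both cases $(\Psi^\varepsilon)^{\pm1}$ converges uniformly to $(\Psi^0)^{\pm1}$, with all spatial derivatives.

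Put $U^\varepsilon_t=(\Psi^\varepsilon_t)^{-1}(X^\varepsilon_t)$. For $\varphi\in C_c^\infty$, the functions $\varphi_t=\varphi\circ(\Psi_t^\varepsilon)^{-1}$ form a test family, and
$$(\mathcal A\varphi_t)\circ\Psi^\varepsilon_t\longrightarrow\mathcal G_t\varphi:=\big(\mathcal A(\varphi\circ(\Psi_t^0)^{-1})\big)\circ\Psi^0_t$$
uniformly in time and space.

By Itô's formula, $\mathcal G_t$ is the generator of $U_t=(\Psi_t^0)^{-1}(X_t)$, where $X$ solves (5). The equation for $U$ has bounded Lipschitz coefficients. Proposition 6 and Lemma 7 give $U^\varepsilon\Rightarrow U$. Hence $X^\varepsilon=\Psi^\varepsilon(U^\varepsilon)\Rightarrow X$. ∎

### Proof of Theorem B

Put $\eta=\varepsilon^{H-1/2}$, so that $\bar X=X^\varepsilon-\eta\Xi^\varepsilon$. The pair $(X^\varepsilon,\Xi^\varepsilon)\in\mathbb R^{2d}$ solves (6) with driver $Z=\eta^{-1}(t,B)$ and coefficients
$$\widehat F_k(x,\xi,y)=\big(\eta F_k(x,y),\ F_k(x,y)-\bar F_k(x-\eta\xi)\big).$$
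This is immediate for Lipschitz drivers, and it passes to the limit. The coefficients are $O(1)$, and the driver has the form (15).

The averaged flow of this system moves both $x$ and $x-\eta\xi$ by the flow $\Psi_t$ of Section 1.2. The function
$$u_t(x,\xi)=\frac{\Psi_t^{-1}(x)-\Psi_t^{-1}(x-\eta\xi)}{\eta}=\int_0^1D(\Psi_t^{-1})(x-s\eta\xi)\,\xi\,ds$$
is therefore constant along that flow.

Since $\Psi_t$ is Lipschitz, $|\xi|\le C|u_t(x,\xi)|$. So for $\varphi\in C_c^\infty(\mathbb R^d)$, the functions $\varphi_t=\varphi\circ u_t$ are supported in a fixed set $\{|\xi|\le C\}$. On that set all derivatives of $u_t$ are bounded uniformly in $\eta$. Hence $\varphi_t$ is a test family.

The analogue of $G_k$ for the enlarged system is $(\eta G_k,G_k)$. Since $\Pi G_k=0$, the operator (4) for the enlarged system satisfies
$$\widehat{\mathcal A}\varphi_t=\tfrac12a(x):\nabla_\xi^2\varphi_t+O(\eta).$$

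Put
$$U^\varepsilon_t=u_t(X_t^\varepsilon,\Xi_t^\varepsilon)=\eta^{-1}\big(\Psi_t^{-1}(X^\varepsilon_t)-x_0\big).$$
At the point $(X_t^\varepsilon,\Xi_t^\varepsilon)$ we have $\nabla_\xi u_t=J_t^{-1}$ and $|\nabla_\xi^2u_t|\le C\eta$. Also, $|X^\varepsilon_t-\bar X_t|\le C\eta$ whenever $U_t^\varepsilon\in\operatorname{supp}\varphi$. Consequently,
$$\Big|\widehat{\mathcal A}\varphi_t(X_t^\varepsilon,\Xi^\varepsilon_t)-\tfrac12J_t^{-1}a(\bar X_t)J_t^{-\top}:\nabla^2\varphi(U^\varepsilon_t)\Big|\le C\eta .$$

Proposition 6 and Lemma 7 now give $U^\varepsilon\Rightarrow\int_0^\cdot J_s^{-1}\sigma(\bar X_s)\,dW'_s$. The theorem follows from
$$\Xi^\varepsilon_t=\int_0^1D\Psi_t(x_0+s\eta U_t^\varepsilon)\,U^\varepsilon_t\,ds.\tag{17}$$
∎

### Optimality in Theorem C

By Section 2.1, the condition $a(x_0)\ne0$ does not depend on $H$. For any $H\in(\beta,1)$, almost every fBm path is $\beta$-Hölder, and the limit in Theorem B is nonzero. For such a path the error is not $o(\varepsilon^{H-1/2})$ in probability. Letting $H\downarrow\beta$ excludes every exponent larger than $\beta-1/2$. ∎

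### Proof of Theorem D

Now $\kappa$ may be taken arbitrarily small. In either of the proofs of Theorems A and B, fix $\varphi\in C_c^\infty$ and put $I_t=\varphi(U_t^\varepsilon)$. Let $p\ge2$ be even.

Apply Proposition 6 to the test families $\varphi_t^j$, $1\le j\le p$. Expand $(I_t-I_s)^p$ as a polynomial in $I_t$ with bounded $\mathcal F_s$-measurable coefficients. The martingale terms then have mean zero. Since the operator (4) has order two and no zeroth-order term, and $I$ is bounded,
$$E(I_t-I_s)^p\le C\int_s^tE(I_r-I_s)^{p-2}\,dr+C\varepsilon^\nu .$$
By induction on $p$, $E(I_t-I_s)^p\le C(t-s)^{p/2}+C\varepsilon^\nu$.

Combining this with (12) and (11) gives
$$\|I_t-I_s\|_p\le C\begin{cases}(t-s)^{1/2},&t-s\ge\varepsilon^{2\nu/p},\\ (t-s)^{1/2-\kappa p/\nu},&\varepsilon\le t-s\le\varepsilon^{2\nu/p},\\ (t-s)^{\min(H,1/2)-\kappa},&t-s\le\varepsilon.\end{cases}$$
In the middle range we used that the right side of (12) is at most $C\varepsilon^{-2\kappa}(t-s)^{1/2}$.

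Fix $\gamma<\gamma'<\min(H,1/2)$. Choose $p$ large and then $\kappa$ small, noting that $\nu\to c/4$ as $\kappa\to0$. Kolmogorov's criterion shows that $\varphi(U^\varepsilon)$ is bounded in probability in $C^{\gamma'}$.

Take $\varphi$ equal to a coordinate function on a large ball. Since $U^\varepsilon$ is tight in the uniform topology, $U^\varepsilon$ is itself bounded in probability in $C^{\gamma'}$. By (R2), the same holds for $X^\varepsilon=\Psi^\varepsilon(U^\varepsilon)$ in Theorem A and, using (17), for $\Xi^\varepsilon$ in Theorem B. The compact embedding $C^{\gamma'}\subset C^\gamma$ completes the proof. ∎
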